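# Continuous spectrum and Eisenstein series for Riemann moduli spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Laplacians of the Kähler–Einstein and Ricci metrics on $\mathcal M_{g,n}$ are shown to have a spectral decomposition of Langlands type, throughout the stable range and on forms of every degree. There is one summand for each stable graph, built from square-integrable eigenforms at the vertices and one free momentum for each edge. There is no singular continuous spectrum. Away from a closed countable set of thresholds, the resolvent continues meromorphically through the spectrum and the decomposition is given by Eisenstein series which are analytic in the momenta. The same results hold for the complete Kähler–Einstein metric on the complement of any simple normal crossing divisor with ample log canonical bundle. The analogue of Langlands' functional equations fails, already for $\mathcal M_{0,5}$.

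## Introduction

The moduli space $\mathcal M_{g,n}$, $2g-2+n>0$, is the complement of a normal crossing divisor in the compact orbifold $\overline{\mathcal M}_{g,n}$. The strata are indexed by stable graphs $\Gamma$, with a vertex for each component of a nodal curve and an edge for each node. The stratum of $\Gamma$ is the quotient of $\mathcal M_\Gamma=\prod_v\mathcal M_{g_v,n_v}$ by $\operatorname{Aut}\Gamma$. We consider two complete Kähler metrics of finite volume on $\mathcal M_{g,n}$; see [LSY]. They are the Kähler–Einstein metric and the Ricci metric of the Weil–Petersson metric, normalized respectively by
$$\operatorname{Ric}(h)=-h,\qquad h=-\tfrac23\operatorname{Ric}(h_{\rm WP}).$$

Melrose and Zhu [MZ] found a full expansion of $h_{\rm WP}$ in the variables $s_j,\theta_j$, where $z_j=\exp(-1/s_j+i\theta_j)$ are the plumbing parameters. They deduced that the Ricci metric is modelled on a product of hyperbolic cusps. Pointing to the analogy with locally symmetric spaces, they asked for the structure of the continuous spectrum of such metrics. For arithmetic quotients the answer is the theorem of Selberg and Langlands [La]: all of $L^2$ is generated by the discrete spectra of the boundary components. We prove the corresponding theorem for moduli spaces. Write $L^2_{\rm pp}$ for the closed span of the square-integrable eigenfunctions.

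**Theorem 1.** *For either metric and every stable $(g,n)$, the wave operators give unitary maps*
$$\Omega^\pm:\ \bigoplus_\Gamma\Big(L^2\big(\mathbb R_+^{\operatorname{Edges}(\Gamma)}\big)\otimes\bigotimes_vL^2_{\rm pp}(\mathcal M_{g_v,n_v})\Big)^{\operatorname{Aut}\Gamma}\longrightarrow L^2(\mathcal M_{g,n})$$
*which carry $\sum_e(\xi_e^2+\frac14)+\sum_v\Delta_v$ to the Laplacian. Each factor has the metric of the same kind, and the graph without edges gives the point spectrum. The same holds for the Hodge Laplacian, with eigenforms at the vertices and an additional factor $\Lambda^*\mathbb C^2$ for each edge.*

So in positive dimension the absolutely continuous spectrum is $[\frac14,\infty)$ and the singular continuous spectrum is empty. On functions, the multiplicity just above $\frac14$ is the number of boundary divisors. In dimension at least two it is infinite above $\frac12$. For the Kähler–Einstein metric $\mathcal M_{1,1}$ is the modular surface, so each Maass cusp form, of eigenvalue $\mu$, gives a branch $[\mu+\frac14,\infty)$ of the spectrum of $\mathcal M_g$.

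The theorem is deduced from a general one. Let $\overline M$ be a compact complex orbifold and $Z=Z_1\cup\dots\cup Z_m$ a simple normal crossing divisor. Put
$$Z_I=\bigcap_{j\in I}Z_j,\qquad M_I=Z_I\setminus\bigcup_{j\notin I}Z_j,\qquad M=M_\emptyset .$$
Empty strata are ignored, and the subscript $\emptyset$ is usually dropped. A *multi-cusp metric* on $M$ approaches, near each $Z_j$, the product of a hyperbolic cusp and a multi-cusp metric on $M_j$; see Definition 1.1. Whenever $K_{\overline M}+Z$ is ample, the complete Kähler–Einstein metric is of this type.

Let $H_I$ be the Hodge Laplacian of $M_I$, acting on $\mathcal H_I=L^2(M_I;\Lambda^*)\otimes\Lambda^*(\mathbb C^2)^I$. Its set of *thresholds* is
$$\mathcal T_I=\bigcup_{L\supsetneq I}\big\{\mu+\tfrac14|L\setminus I|:\ \mu\text{ an eigenvalue of }H_L\big\}.$$
The exhaustion $\rho$ below is defined in §1; it is comparable to the distance function at infinity.

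**Theorem 2.** *The following hold for any multi-cusp metric.*

(a) *The wave operators give unitary maps $\Omega^\pm:\bigoplus_IL^2(\mathbb R_+^I;\mathcal H_I^{\rm pp})\to\mathcal H$ which carry $\sum_{j\in I}(\xi_j^2+\frac14)+H_I$ to $H$.*

(b) *The set $\mathcal T$ is closed and countable. In its complement the eigenvalues of $H$ have finite multiplicity and no accumulation point.*

(c) *If $\lambda_0\in\mathbb R\setminus\mathcal T$ and $\epsilon>0$, then $(H-\lambda)^{-1}:e^{-\epsilon\rho}\mathcal H\to e^{\epsilon\rho}\mathcal H$ continues meromorphically from $\operatorname{Im}\lambda>0$ to a neighbourhood of $\lambda_0$, with poles of finite rank.*

The wave operators are synthesized from generalized eigenforms with incoming term $\varphi\prod_{j\in I}s_j^{-1/2+i\xi_j}$. These take the place of Eisenstein series, and we give them that name.

**Theorem 3.** *Let $I\ne\emptyset$ and let $\varphi\in\mathcal H_I$ be an eigenvector with eigenvalue $\mu\notin\mathcal T_I$. For $L\subset I$ put $\lambda_L(\xi)=\mu+\sum_{j\in I\setminus L}(\xi_j^2+\frac14)$. Let $\mathcal R\subset\mathbb R_+^I$ be the open set of full measure on which $\lambda_L(\xi)\notin\mathcal T_L$ for all $L$. There are smooth solutions $E(\varphi,\xi)$ of $HE=\lambda_\emptyset(\xi)E$, holomorphic for $\xi$ in a complex neighbourhood of $\mathcal R$, such that*
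$$\Omega^-(b\otimes\varphi)=(2\pi)^{-|I|/2}\int b(\xi)E(\varphi,\xi)\,d\xi,\qquad b\in C_c^\infty(\mathcal R).$$

In Langlands' theory the functional equations say that scattering preserves the spectral parameter up to the Weyl group. Here the individual momenta need not be conserved.

**Theorem 4.** *Consider functions on $\mathcal M_{0,5}$ with the Kähler–Einstein metric. The part of $(\Omega^+)^*\Omega^-$ acting between the summands with two edges does not commute with $\max(\xi_1,\xi_2)$. Hence the incoming Eisenstein series at $(\xi_1,\xi_2)$ are not, in general, linear combinations of the outgoing ones at $(\xi_1,\xi_2)$ and $(\xi_2,\xi_1)$.*

We do not decide whether $\mathcal T$ is discrete, and the continuations above are only to a neighbourhood of the real points.

The incomplete metric $h_{\rm WP}$ itself has discrete spectrum on functions [JMMV]. For complete metrics, the closest earlier work falls into three groups:

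- ends of rank one, which correspond to a smooth divisor, treated by Müller [Mu1] and Vaillant [Va];
- cylindrical corners of codimension two, treated by Müller [Mu2] and Cano García [Ca];
- symmetric spaces, where Mazzeo and Vasy [MV] use many-body methods.

To our knowledge, even the absence of singular continuous spectrum was not known for the two metrics above on any moduli space of dimension at least two. The leading asymptotics of the Kähler–Einstein metric which we need are due, on manifolds, to Schumacher [Sc] and to Rochon and Zhang [RZ].

The proofs treat the nodes as interacting particles, so that Theorem 2(a) is an analogue of many-body asymptotic completeness [SS]. After the geometric preparation in §§1–3 there are four steps.

1. In §4 we prove a Mourre estimate [Mo], by an induction modelled on that of Froese and Herbst [FH].
2. In §5 the Laplacian is deformed in the manner of Balslev and Combes [BC]. Dilation analyticity is not available. We instead use a distortion in momentum, an idea from the one-body theory [Si], chosen with finite propagation in each cusp variable. The passage from a Mourre estimate to a local deformation follows the idea of [EMR].
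3. In §6 completeness is obtained from the Mourre estimate and the method of Enss [En], applied to one divisor at a time.
4. In §7 the Eisenstein series are found by solving a triangular system over the strata.

Theorems 1 and 4 are proved in §8.

## 1. Multi-cusp metrics

Local statements are made in uniformizing charts. Choose defining sections $\sigma_j$ of $\mathcal O(Z_j)$ and hermitian norms with $|\sigma_j|<1/e$. Set
$$x_j=\log\log(1/|\sigma_j|),\qquad\rho=\sum_jx_j .$$
On $M_I$ the indices $j\in I$ are omitted.

A smooth chart $(z,\tau)$ is *admissible* if it has one complex coordinate $z_j$ for each divisor meeting it, and $z_j$ is a smooth non-vanishing multiple of a holomorphic defining function. In such a chart we also write $z_j=\exp(-e^{x_j}+i\theta_j)$, so that $s_j=e^{-x_j}$, and use the *cusp frame*
$$\partial_{x_j},\qquad e^{x_j}\partial_{\theta_j},\qquad\partial_\tau .$$
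A function, tensor or differential operator is $O(w)$ if its coefficients in this frame, and all their derivatives along the frame, are bounded by multiples of $w$. The bounds are locally uniform on $\overline M$, and so uniform up to all corners.

**Definition 1.1.** A metric $h$ on $M$ is *multi-cusp* if there are $\delta\in(0,1]$ and metrics $h_I$ on the $M_I$, with $h_\emptyset=h$, such that $h_I$ and $h_I^{-1}$ are $O(1)$ and
$$h_I=dx_j^2+e^{-2x_j}d\theta_j^2+h_{I\cup\{j\}}+O(e^{-\delta x_j}),\qquad j\notin I.\tag{1.1}$$

This does not depend on the admissible charts. Indeed, multiplying $z_j$ by a smooth unit changes $x_j$ and $e^{-x_j}d\theta_j$ by $O(e^{-x_j})$. Also, a smooth function differs from its restriction to $z_j=0$ by $O(e^{-Nx_j})$ for every $N$. So the projections to $Z_j$ defined by two charts agree to that order in the cusp frame.

It is convenient to have exactly compatible product structures at the divisors. The following lemma is proved in the Appendix.

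**Lemma 1.2.** *For $R_0$ large, each $U_j=\{x_j>R_0\}$ is a bundle of punctured discs $\pi_j:U_j\to M_j$, with a circle action on the fibers. There is a finite atlas of admissible "product charts" with the following properties.*

(i) *A chart meeting $U_j$ contains entire fibers of $\pi_j$ and has $|z_j|=|\sigma_j|$. In it $\pi_j$ forgets $z_j$ and the circle rotates $z_j$.*

(ii) *There is a subordinate partition of unity which is independent of $z_j$ on $U_j$, for each $j$.*

(iii) *There are 1-forms $\vartheta_j$ and a multi-cusp metric $h^0$ such that $h^0=dx_j^2+e^{-2x_j}\vartheta_j^2+\pi_j^*h^0_j$ on $U_j$. In a product chart $\vartheta_j-d\theta_j$ is smooth across $Z$, and on each $U_l$ it is pulled back by $\pi_l$.*

*These data induce data of the same kind on every $M_I$.*

## 2. The Ricci and Kähler–Einstein metrics

In a holomorphic chart, $-2i\partial\bar\partial x_j$ is the Kähler form of $dx_j^2+e^{-2x_j}d\theta_j^2$, and the operator $i\partial\bar\partial$ is $O(1)$.

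We use the following result of Melrose and Zhu [MZ, Theorem 2 and its proof in §7]. A function is *log-smooth* if it has a joint conormal expansion in the $s_j^a(\log s_j)^b$, with integers $0\le b\le a$. Let $G$ be the matrix of the Weil–Petersson co-metric in a holomorphic frame $dz_j/z_j$, $d\tau_l$. Then:

- the functions $s_j^3G_{j\bar j}$, and all the other entries of $G$, are log-smooth;
- their $\theta_j$-derivatives vanish to infinite order at $s_j=0$;
- at $s_j=0$ the function $s_j^3G_{j\bar j}$ is a positive constant, and deleting the $j$th row and column of $G$ leaves the Weil–Petersson co-metric of the divisor.

**Proposition 2.1.** *In each chart of $\overline{\mathcal M}_{g,n}$ the Ricci metric satisfies the estimates of Definition 1.1. The metrics on the strata are the products of the Ricci metrics of their factors.*

*Proof.* Multiply the $j$th row of $G$ by $s_j^3$, for each normal index $j$, and let $q$ be the determinant of the result. It is log-smooth and its $\theta_j$-derivative vanishes to infinite order at $s_j=0$. Hence $q=O(1)$ and $q-q|_{s_j=0}=O(e^{-x_j/2})$.

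At $s_j=0$ the $j$th row has only its diagonal entry. So $q|_{s_j=0}$ is a positive constant times the corresponding function for the divisor. By induction on dimension $q$ is positive up to all faces.

The Kähler form of $h$ is
$$-\tfrac23\,i\partial\bar\partial\log\det G=i\partial\bar\partial\Big(-2\sum_jx_j-\tfrac23\log q\Big).$$
This gives (1.1) and $h=O(1)$, and likewise on each stratum. The coefficients of $h$ extend continuously to the faces. There they are those of a sum of cusp metrics and the Ricci metric of a stratum, which is positive definite because Weil–Petersson curvature is negative [Wo]. By compactness $h^{-1}=O(1)$. ∎

For manifolds the next statement is that of [Sc] and [RZ]. We include a proof in the uniform form needed here.

**Proposition 2.2.** *If $K_{\overline M}+Z$ is ample, the complete Kähler–Einstein metric on $M$ is multi-cusp, and $h_I$ is the Kähler–Einstein metric of $M_I$.*

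*Proof.* Let $d=\dim\overline M$. A positively curved metric on $K_{\overline M}+Z$ defines a volume form on $M$; let $\Psi$ be its product with $e^{-2\rho}$. If the norms $|\sigma_j|$ are scaled to be small, $\omega_0=i\partial\bar\partial\log\Psi$ is Kähler and, by direct differentiation, multi-cusp with $\delta=1$. By adjunction its boundary metrics come from the same construction on the $Z_I$.

By the theorem of Kobayashi and Tian–Yau [Ko], [TY], the Kähler–Einstein form is $\omega=\omega_0+i\partial\bar\partial u$, where $\omega^d=e^u\Psi$, $u=O(1)$, and $\omega$ is uniformly equivalent to $\omega_0$. Let $u_j$ be the corresponding function on $M_j$.

The form $\omega'=\omega_0+i\partial\bar\partial\pi_j^*u_j$ is the sum of the cusp form, the Kähler–Einstein form of $M_j$, and $O(e^{-x_j})$. So it is Kähler for large $x_j$, and for a constant $c$
$$(\omega')^d=e^{\pi_j^*u_j+c}\,\Psi\,\big(1+O(e^{-x_j})\big).$$
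The function $w=u-\pi_j^*u_j-c$ therefore satisfies
$$\mathcal Lw-w=O(e^{-x_j}),\qquad\mathcal L=\int_0^1\operatorname{tr}_{\omega'+t(\omega-\omega')}i\partial\bar\partial\;dt .$$
The operator $\mathcal L$ is uniformly elliptic and $O(1)$. Thus $|\mathcal Le^{-\delta x_j}|\le C\delta e^{-\delta x_j}$ and $|\mathcal L\rho|\le C$.

Take $C\delta\le\frac12$, fix a large $R$, and then take $C'$ large. On $\{x_j\ge R\}$ consider the functions
$$\pm w-C'e^{-\delta x_j}-\epsilon(\rho+C).$$
They are negative on the boundary, tend to $-\infty$ at infinity, and have positive image under $\mathcal L-1$. By the maximum principle they are non-positive. Letting $\epsilon\to0$ gives $|w|\le C'e^{-\delta x_j}$.

After the angles are unwound the geometry is bounded, so interior Schauder estimates give $w=O(e^{-\delta x_j})$. This proves (1.1) on $M$. The same argument applies to each $M_I$. ∎

## 3. The model operators

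Fix a multi-cusp metric. The positive square root of $(h^0)^{-1}h$, together with the square root of the ratio of the volume forms, identifies the $L^2$ forms of $h$ unitarily with those of $h^0$. We transfer $H$ by this map, and similarly each $H_I$.

In a product chart we represent a form by its coefficients in the coframe $dx_j$, $e^{-x_j}\vartheta_j$, $d\tau$, multiplied by $\prod_j(2\pi)^{1/2}e^{-x_j/2}$. Let $W^k$ be the Sobolev space defined by the cusp frame. The metric is complete, and its curvature and connection coefficients are $O(1)$. By Bochner's formula $H$ is self-adjoint with domain $W^2$, and $C_c^\infty$ is a core.

Let $\Pi_j$ be the average over the circle action on $U_j$. Poincaré's inequality on the circle gives
$$\|(1-\Pi_j)u\|_{L^2(x_j>r)}\le Ce^{-r}\|u\|_{W^1}.\tag{3.1}$$
The invariant $L^2$ forms on $U_j$ are isometrically identified with $L^2((R_0,\infty);\mathcal H_j)$. On $L^2(\mathbb R;\mathcal H_j)$ put
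$$G_j=D_j^2+\tfrac14+H_j,\qquad D_j=-i\partial_{x_j}.$$

**Lemma 3.1.** *On forms supported in $U_j$,*
$$H\Pi_j=G_j\Pi_j+Q_j\Pi_j,\qquad\Pi_jH=G_j\Pi_j+\Pi_jQ_j^*,\tag{3.2}$$
*where $Q_j=O(e^{-\delta x_j})$ is a differential operator of order two.*

*Proof.* Up to an error of the stated kind we may replace $h$ by $dx_j^2+e^{-2x_j}\vartheta_j^2+\pi_j^*h_j$. On invariant forms, $d$ is the sum of the differential of the cusp, that of $M_j$, and a term containing $e^{-x_j}d\vartheta_j=O(e^{-x_j})$. In our normalization the differential of the cusp is $\partial_{x_j}+\frac12$ on functions and $\partial_{x_j}-\frac12$ on the coefficient of $e^{-x_j}\vartheta_j$. Its Laplacian is therefore $D_j^2+\frac14$ in every degree. This gives the first identity, and the second is its adjoint. ∎

Call a function $F$ in a product chart *tame* if $F=O(1)$ and, for some $\delta>0$ and every $j$,
$$F=\ell_jF+O(e^{-\delta x_j}),\qquad\ell_jF\text{ independent of }z_j .$$
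The coefficients of $H$ are tame. The operations $\ell_j$ are uniform limits, so they commute and preserve tameness.

Let $\chi_j=\chi(x_j)$, where $0\le\chi\le1$ is smooth, vanishes for $x\le R_0$ and equals 1 for $x\ge R_0+1$. For any set $S$ of normal indices of the chart,
$$F=\sum_{N\subset S}F_N,\qquad F_N=\prod_{j\in N}(1-\chi_j\ell_j)\prod_{j\in S\setminus N}\chi_j\ell_j\;F .\tag{3.3}$$
The term $F_N$ is $O(e^{-\delta x_j})$ for each $j\in N$. Taking the geometric mean,
$$F_N=O\Big(\exp\big(-\delta'\sum_{j\in N}x_j\big)\Big),\qquad\delta'=\delta/\dim\overline M .\tag{3.4}$$
It depends on $z_j$, $j\in S\setminus N$, only through the factor $\chi_j$.

## 4. A positive commutator

Put
$$v(\xi)=\frac{\xi-\sin\xi}{\xi^2}=\int_0^1(1-y)\sin(\xi y)\,dy,\qquad k(\xi)=2\xi v(\xi)=2\Big(1-\frac{\sin\xi}\xi\Big).$$
Both functions are holomorphic and bounded in the strip $|\operatorname{Im}\xi|<1$. The operator $v(D)$ is convolution with a bounded function supported in $[-1,1]$. On the real line $k\ge0$, and for each $\Lambda$ there is $c_\Lambda>0$ with $k(\xi)\ge c_\Lambda\xi^2$ when $\xi^2\le\Lambda$.

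Choose smooth $\zeta,\tilde\zeta\ge0$ with $\zeta^2+\tilde\zeta^2=1$, $\zeta=0$ on $(-\infty,1]$ and $\zeta=1$ on $[2,\infty)$. For $R\ge R_0+3$ define
$$f(x)=\int_0^x\zeta(y/R)^2dy,\qquad a_j=\tfrac12\big(f(x_j)v(D_j)+v(D_j)f(x_j)\big)\Pi_j,\qquad A=\sum_ja_j .$$
In a product chart $a_j$ acts only on the variables $x_j,\theta_j$, so the $a_j$ commute. The same construction on $M_I$ gives $A_I$.

We have $i[D^2,f]=Df'+f'D$. Commuting $\zeta(x/R)$ through $D$ or $v(D)$ costs a factor $C/R$. The terms in (3.2) involving $Q_j$ contribute at most $CRe^{-\delta R}$ to $[H,a_j]$. Hence $B=i[H,A]$ satisfies
$$\|B-K\|_{W^2\to L^2}\le C/R,\qquad K=\sum_j\zeta(x_j/R)\,k(D_j)\,\zeta(x_j/R)\,\Pi_j .\tag{4.1}$$
The operator $K$ is bounded and non-negative.

Let $\mathcal S_I$ be the union of $\mathcal T_I$ and the eigenvalues of $H_I$. Then $\mathcal T=\bigcup_j(\mathcal S_j+\frac14)$.

**Lemma 4.1.** *Suppose $\lambda\le\Lambda$, $\|u_n\|=1$ and $(H-\lambda)u_n\to0$. For every $R$,*
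$$\liminf\langle Ku_n,u_n\rangle\ge c_\Lambda\operatorname{dist}(\lambda,\mathcal S).$$
*If $u_n\to0$ weakly, $\mathcal S$ may be replaced by $\mathcal T$.*

*Proof.* The second assertion implies the first. Indeed, the first is trivial if $\lambda$ is an eigenvalue, and otherwise $u_n\to0$ weakly. We prove the second by induction on dimension. If $M$ is compact there is no such sequence.

The $u_n$ are bounded in $W^2$, so they tend to zero in $L^2_{\rm loc}$. Choose $r_n\to\infty$ so slowly that their mass on $\{\max_jx_j\le2r_n\}$ tends to zero. Put
$$\phi_j=\zeta(x_j/r_n)\prod_{l<j}\tilde\zeta(x_l/r_n),\qquad w_{j,n}=\Pi_j\phi_ju_n .$$
Outside that set $\sum\phi_j^2=1$. The commutators of $\phi_j$ with $H$ and $K$, applied to $u_n$, tend to zero. By (3.1) and (3.2),
$$\sum_j\|w_{j,n}\|^2\to1,\qquad(G_j-\lambda)w_{j,n}\to0,$$
$$\langle Ku_n,u_n\rangle=\sum_j\big\langle(k(D_j)+K_j)w_{j,n},w_{j,n}\big\rangle+o(1),$$
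where $K_j$ is the operator $K$ of $M_j$.

For every $\epsilon>0$ there is $C_\epsilon$ such that, for all $\lambda'\in[-1,\Lambda]$ and $u\in W^2(M_j)$,
$$\langle K_ju,u\rangle\ge\big(c_\Lambda\operatorname{dist}(\lambda',\mathcal S_j)-\epsilon\big)\|u\|^2-C_\epsilon\|(H_j-\lambda')u\|^2 .\tag{4.2}$$
Otherwise, unit counterexamples with $C_\epsilon\to\infty$ and $\lambda'$ convergent would contradict the inductive hypothesis.

Take the Fourier transform of $w_{j,n}$ in $x_j$. The part with $\xi^2>\lambda$ tends to zero, since $G_j-\lambda\ge\frac14$ there. For $\xi^2\le\lambda$ apply (4.2) with $\lambda'=\lambda-\frac14-\xi^2$, and note that
$$k(\xi)+c_\Lambda\operatorname{dist}(\lambda',\mathcal S_j)\ge c_\Lambda\operatorname{dist}(\lambda-\tfrac14,\mathcal S_j)\ge c_\Lambda\operatorname{dist}(\lambda,\mathcal T).$$
Integrate in $\xi$ and sum over $j$. Then let $n\to\infty$ and $\epsilon\to0$. ∎

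**Proposition 4.2.** *If $\lambda_0\notin\overline{\mathcal T}$ and $R$ is large enough, there are $c_0,C>0$ and an operator $Y\ge0$ of finite rank such that*
$$\langle(B+Y)u,u\rangle\ge c_0\|u\|^2-C\|(H-\lambda_0)u\|^2,\qquad u\in W^2.\tag{4.3}$$
*If $\lambda_0$ is not an eigenvalue one may take $Y=0$.*

*Proof.* Fix $\Lambda>|\lambda_0|$ and $0<2c_0\le c_\Lambda\operatorname{dist}(\lambda_0,\mathcal T)$. Let $P_n$ be orthogonal projections of finite rank increasing to the identity. Suppose (4.3) fails for unit vectors $u_n$, with $C=n$ and $Y=nP_n$.

Since $B$ is bounded from $W^2$ to $L^2$, this forces $(H-\lambda_0)u_n\to0$ and $P_nu_n\to0$. So $u_n\to0$ weakly. By (4.1) and Lemma 4.1, $\liminf\langle Bu_n,u_n\rangle\ge2c_0-C'/R$, with $C'$ independent of $R$. This is a contradiction for large $R$.

If $\lambda_0$ is not an eigenvalue the weak convergence is automatic, and $Y$ is not needed. ∎

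## 5. Continuation of the resolvent

We need estimates on all the iterated commutators with $A$. For use in §7 we allow operators between different strata.

Let $L'\subset L$. Call $V:W^2(M_L)\to\mathcal H_{L'}$ *tame* if it is a finite sum of terms, each supported in a product chart, of the form $u\mapsto F\cdot Pu$. Here:

- $P$ is a product of at most two fields of the cusp frame of $M_L$;
- $Pu$ is regarded as independent of $z_j$ for $j\in L\setminus L'$;
- $F$ is a tame matrix on $M_{L'}$, with $\ell_jF=0$ for $j\in L\setminus L'$.

For example $H_L$ is tame, with $L'=L$. Write $\operatorname{ad}V=A_{L'}V-VA_L$. From now on constants may depend on $R$.

**Proposition 5.1.** *If $V$ is tame then $\|\operatorname{ad}^nV\|_{W^2\to L^2}\le C^{n+1}n!$ for all $n$.*

*Proof.* Let $-1\le\epsilon<\epsilon'\le1$ and $k\le2$. Since $f$ grows linearly and $v(D)$ has finite propagation, $a_j$ maps $e^{\epsilon x_j}W^k$ to $e^{\epsilon'x_j}W^k$ with norm at most $C/(\epsilon'-\epsilon)$. Dividing $[\epsilon,\epsilon']$ into $n$ equal parts gives
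$$\|a_j^n\|_{e^{\epsilon x_j}W^k\to e^{\epsilon'x_j}W^k}\le\Big(\frac{Cn}{\epsilon'-\epsilon}\Big)^n.\tag{5.1}$$
The same bound holds for $A^n$ with $\rho$ in place of $x_j$.

We have $\operatorname{ad}=\sum_j\operatorname{ad}_j$, where $\operatorname{ad}_j$ is the commutator with $a_j$ if $j\notin L$, and left multiplication by $a_j$ if $j\in L\setminus L'$. These operations commute. By the multinomial theorem it suffices to bound $\prod_j\operatorname{ad}_j^{\nu_j}(FP)$ by $C^{|\nu|+1}\prod_j\nu_j!$.

Apply (3.3) with all the normal indices of the chart, and consider one term $F_NP$. It vanishes unless $N\supset L\setminus L'$. Write $P=P'\prod_jP_j$, where $P'$ involves only $\tau$ and $P_j$ only $x_j,\theta_j$.

*Indices $j\notin N$.* Here $a_j$ commutes with $F_N$, so $\operatorname{ad}_j^\nu$ acts on $P_j$ alone. Let $\nu\ge1$. If $P_j$ contains $\partial_{\theta_j}$ the result is zero, because $\partial_{\theta_j}\Pi_j=0$. Otherwise $P_j=p(D_j)$ with $\deg p\le2$. Then $\operatorname{ad}_jP_j$ is bounded on $L^2$, since $\xi v(\xi)$ and the derivatives of $f$ are bounded. Moreover $\operatorname{ad}_j^\nu P_j$ moves supports by at most $\nu$. Split its argument at $x_j=2R+\nu+1$.

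- On the upper part only the region where $f'=1$ is seen. There the operator is, up to a power of $i$, the Fourier multiplier $(v\partial_\xi)^\nu p$. Both $v$ and $vp'$ are bounded in the strip, so Cauchy's estimates bound this multiplier by $C^\nu\nu!$.
- On the lower part expand the remaining $\nu-1$ commutators. Each factor $a_j$ acts on a function supported in $x_j\le2R+2\nu+1$, where its norm is at most $C\nu$. The total is at most $(C\nu)^\nu$.

Thus $\|\operatorname{ad}_j^\nu P_j\|_{L^2\to L^2}\le C^\nu\nu!$. This operator commutes with all the other factors and can be taken out on the left.

*Indices $j\in N$.* Expand each $\operatorname{ad}_j^{\nu_j}$ into at most $2^{\nu_j}$ terms, with powers of $a_j$ on the two sides. By (3.4), $F_N$ supplies a factor $e^{-\delta'x_j/2}$ for each side and each such $j$. Now (5.1) gives the required bound. ∎

For small $\kappa>0$ we can therefore define
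$$V_\kappa=\sum_{n\ge0}\frac{(-\kappa)^n}{n!}\operatorname{ad}^nV:\ W^2\to L^2 .$$
In particular
$$\|H_\kappa-H+i\kappa B\|_{W^2\to L^2}\le C\kappa^2.\tag{5.2}$$

Fix a small $\epsilon>0$ and take $\kappa\ll\epsilon$. By (5.1) the power series $e^{\pm\kappa A}$ converge as maps $e^{-\epsilon\rho}W^k\to W^k$ and $W^k\to e^{\epsilon\rho}W^k$, for $k\le2$. Multiplying absolutely convergent series gives
$$e^{\kappa A}e^{-\kappa A}=1\ \text{ on }e^{-\epsilon\rho}L^2,\qquad Ve^{\kappa A_L}=e^{\kappa A_{L'}}V_\kappa\ \text{ on }W^2.\tag{5.3}$$

**Proposition 5.2.** *Let $\lambda_0\notin\overline{\mathcal T}$, with $R$ and $c_0$ as in Proposition 4.2. For small $\kappa>0$, the inverse $(H_\kappa-\lambda)^{-1}:L^2\to W^2$ is meromorphic, with poles of finite rank, on the rectangle*
$$|\operatorname{Re}\lambda-\lambda_0|<\kappa,\qquad-c_0\kappa/4<\operatorname{Im}\lambda<2 .$$

*Proof.* Let $T=H_\kappa-i\kappa Y-\lambda$, and suppose that $\|u\|=1$ and $\|Tu\|\le c_0\kappa/4$. By (5.2), $\|u\|_{W^2}\le C$ and
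$$\|(H-\operatorname{Re}\lambda)u\|\le\|(H-\lambda)u\|\le C\kappa .$$
So $\|(H-\lambda_0)u\|\le C\kappa$, and (4.3) gives
$$-\operatorname{Im}\langle Tu,u\rangle\ge\kappa\langle(B+Y)u,u\rangle+\operatorname{Im}\lambda-C\kappa^2\ge\tfrac34c_0\kappa-C\kappa^2 .$$
This is a contradiction for small $\kappa$. Hence $T$ is uniformly bounded below on the rectangle.

Near $\operatorname{Im}\lambda=1$, both $T$ and $H_\kappa-\lambda$ are invertible by a Neumann series. So $T$ is invertible throughout the rectangle. Since $Y$ has finite rank, the analytic Fredholm theorem applies to $H_\kappa-\lambda$. ∎

*Proof of Theorem 2(b) and (c).* The operator $e^{-\epsilon\rho}He^{\epsilon\rho}-H$ has norm at most $C\epsilon$ from $W^2$ to $L^2$. So if $\lambda$ lies in a given compact subset of the upper half-plane and $\epsilon$ is small, $H-\lambda$ is also invertible on the spaces with weight $e^{\epsilon\rho}$. For $\lambda$ near $\lambda_0+i$, (5.3) then gives
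$$(H-\lambda)^{-1}e^{\kappa A}=e^{\kappa A}(H_\kappa-\lambda)^{-1}\quad\text{on }L^2,\tag{5.4}$$
$$(H-\lambda)^{-1}=e^{\kappa A}(H_\kappa-\lambda)^{-1}e^{-\kappa A}\quad\text{on }e^{-\epsilon\rho}L^2.\tag{5.5}$$
The right side of (5.5) is the required continuation, for any $\lambda_0\notin\overline{\mathcal T}$.

The spectral projection of $H$ at a real point $\mu$ is the strong limit of $-i\eta(H-\mu-i\eta)^{-1}$ as $\eta\downarrow0$. Near $\lambda_0$ it is therefore minus the residue of (5.5). So the eigenvalues have finite multiplicity and do not accumulate outside $\overline{\mathcal T}$.

Inductively, if the $\mathcal S_j$ are closed then so is $\mathcal T$, and then so is $\mathcal S$. All these sets are countable because the Hilbert spaces are separable. ∎

Taking the residue of (5.5) at $\lambda_0$ also shows that every eigenvector with eigenvalue $\lambda_0\notin\mathcal T$ has the form
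$$\varphi=e^{\kappa A}\varphi_\kappa,\qquad\varphi_\kappa\in W^2,\tag{5.6}$$
for all large $R$ and then all small $\kappa$.

## 6. Wave operators and completeness

On $L^2(\mathbb R^I;\mathcal H_I)$ put $G_I=\sum_{j\in I}(D_j^2+\frac14)+H_I$. Let $J_I$ be the map to $\mathcal H$ which multiplies by $\prod_{j\in I}\chi_j$ and regards the result as a torus-invariant form on $\bigcap_{j\in I}U_j$. The wave operators are
$$\Omega_I^\pm=\lim_{t\to\pm\infty}e^{itH}J_Ie^{-itG_I},$$
taken strongly on the subspace where $\pm D_j>0$ for all $j\in I$. That subspace is identified with $L^2(\mathbb R_+^I;\mathcal H_I)$ by
$$b\longmapsto(2\pi)^{-|I|/2}\int e^{\pm i\xi\cdot x}b(\xi)\,d\xi .$$
The map $\Omega^\pm$ of Theorem 2 is the sum of the restrictions of the $\Omega_I^\pm$ to the spaces $L^2(\mathbb R_+^I;\mathcal H_I^{\rm pp})$. We call the ranges of these restrictions *channels*. Complex conjugation exchanges the two signs, so we treat only $\Omega^+$.

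Two elementary estimates are used. First, by (3.2),
$$\|(HJ_j-J_jG_j)w\|\le C\,\|(1+e^{\delta x})^{-1}w\|_{G},\tag{6.1}$$
where $\|\cdot\|_G$ is the graph norm of $G_j$. Second, let $p\in C_c^\infty(\mathbb R)$ and $c>0$, and let $r$ be the distance from $x-y$ to $2t\operatorname{supp}p$. By non-stationary phase, the kernel of $e^{-itD^2}p(D)$ and its derivatives are bounded by
$$C_Nr^{-N}\quad\text{for every }N,\text{ when }r\ge c(1+|t|).\tag{6.2}$$
The remaining factor $e^{-itH_j}$ of $e^{-itG_j}$ commutes with $x$ and preserves the graph norm.

**Lemma 6.1.** *The $\Omega_I^+$ exist, are isometric, and intertwine $G_I$ with $H$. Distinct channels are orthogonal. If $j\in I$, and a superscript $j$ denotes objects belonging to $M_j$, then*
$$\Omega_I^+=\Omega_j^+\big(1\otimes\Omega^{j,+}_{I\setminus\{j\}}\big).\tag{6.3}$$

*Proof.* Take $w=b\otimes u$ with $b\in C_c^\infty(\mathbb R_+)$ and $u\in W^2(M_j)$. By (6.2), $e^{-itG_j}w$ is concentrated in $x>ct$ up to a rapidly decreasing error. By (6.1) the $t$-derivative of $e^{itH}J_je^{-itG_j}w$ is integrable, and the norm of this vector tends to $\|w\|$. So $\Omega_j^+$ exists and is isometric.

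Since $J_I=J_j(1\otimes J^j_{I\setminus\{j\}})$, the general case and (6.3) follow by induction. The intertwining property follows from the definition.

If $j\in I\setminus L$, a state in channel $I$ eventually leaves every set $\{x_j<C\}$. A state $b\otimes\varphi$ in channel $L$ has limiting mass in $\{x_j>C\}$ at most $\|b\|^2$ times that of the eigenvector $\varphi$. This is small for large $C$, so the two states are orthogonal. ∎

The map $\Omega^+$ does not depend on our choices. In terms of the original metrics, changing the hermitian norms or the product charts moves the coordinates $x_j$, $j\in I$, the projection to $M_I$, and the identification of forms by $O(\sum_{j\in I}e^{-\delta x_j})$. This changes $J_Ie^{-itG_I}(b\otimes\varphi)$ by a vector tending to zero. In particular $\Omega^+$ is equivariant for isometric automorphisms of $(\overline M,Z)$.

**Lemma 6.2.** *Let $\psi\in W^2$ be orthogonal to the range of $\Omega_j^+$, and put $\psi_t=e^{-itH}\psi$. For every $\epsilon>0$, the mass of $\psi_t$ in $\{x_j>2\epsilon t\}$ tends to zero as $t\to+\infty$.*

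*Proof.* Put $w_t=\zeta(x/\epsilon t)J_j^*\psi_t$. It is supported in $x\ge\epsilon t$ and bounded in the graph norm. By (3.1) it suffices to show that $\langle\psi_t,J_jw_t\rangle\to0$.

Choose $p_+\in C_c^\infty(0,\infty)$ and $p_-\in C_c^\infty(-\infty,\epsilon/8)$ with $0\le p_++p_-\le1$ and $p_++p_-=1$ on $[-N,N]$. Then $(1-p_+-p_-)(D)w_t$ has norm at most $CN^{-2}$. Since $N$ is arbitrary, it suffices to treat $w_t^\pm=p_\pm(D)w_t$.

For $t'\ge0$, (6.2) shows that the part of $e^{-it'G_j}w_t^+$ in $x<\epsilon t/2+ct'$ decreases rapidly in $t+t'$, for some $c>0$. Integrating (6.1) over $t'\ge0$ gives $(\Omega_j^+-J_j)w_t^+\to0$. Since $\psi_t$ is orthogonal to the range of $\Omega_j^+$, it follows that $\langle\psi_t,J_jw_t^+\rangle\to0$.

For $0\le t'\le t$, (6.2) shows that the part of $e^{it'G_j}w_t^-$ in $x<\epsilon t/2$ decreases rapidly in $t$. Integrating (6.1) over this interval gives
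$$\langle\psi_t,J_jw_t^-\rangle=\langle\psi,J_je^{itG_j}w_t^-\rangle+o(1).$$
The right side tends to zero because the mass of $\psi$ in $\{x_j>\epsilon t/2\}$ does. ∎

*Proof of Theorem 2(a).* It remains to show that the channels span $\mathcal H$. We use induction on dimension; the compact case is clear. By the inductive hypothesis and (6.3), the range of $\Omega_j^+$ is the sum of the channels with $j\in I$.

Suppose that the orthogonal complement of all the channels is non-zero. It reduces $H$, contains no eigenvectors, and is orthogonal to the range of every $\Omega_j^+$. The spectrum of $H$ on it is uncountable, so contains some $\lambda_0\notin\mathcal S$. Choose a unit vector $\psi$ in the complement with spectral support very close to $\lambda_0$. By Proposition 4.2, with $Y=0$,
$$\langle B\psi_t,\psi_t\rangle\ge c_0/2\qquad\text{for all }t .$$

Define $A^T$ in the same way as $A$, but with $f'(y)$ replaced by $\zeta(y/R)^2\tilde\zeta(y/\epsilon T)^2$. Then $\|A^T\|\le C\epsilon T$. By the computation in §4, $B^T=i[H,A^T]$ is bounded from $W^2$ to $L^2$ uniformly for large $T$. Also $(B^T-B)u$ is supported where $\max_jx_j\ge\epsilon T-1$.

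By Lemma 6.2, $\langle(B^T-B)\psi_t,\psi_t\rangle\to0$ as $T\to\infty$, uniformly for $T/2\le t\le T$. Integrating
$$\frac d{dt}\langle A^T\psi_t,\psi_t\rangle=\langle B^T\psi_t,\psi_t\rangle$$
over this interval gives $c_0T/4\le2C\epsilon T+o(T)$. This is false for small $\epsilon$. ∎

## 7. Eisenstein series

Write $e_L=\exp(-i\sum_{j\in L}\xi_jx_j)$. The map $J_L$ extends in the obvious way to $e_L\otimes u$.

**Lemma 7.1.** *There are tame operators $V_{L'L}(\xi)$, $L'\subsetneq L$, such that for $u\in W^2(M_L)$*
$$HJ_L(e_L\otimes u)=J_L\Big(e_L\otimes\big(H_L+\sum_{j\in L}(\xi_j^2+\tfrac14)\big)u\Big)+\sum_{L'\subsetneq L}J_{L'}\big(e_{L'}\otimes V_{L'L}(\xi)u\big).$$
*They are holomorphic in $\xi$ for $|\operatorname{Im}\xi|$ small, with locally uniform bounds in Proposition 5.1.*

*Proof.* In product charts the left side is a sum of terms $e_LF\cdot Pu$. Here $P$ is a product of at most two frame fields of $M_L$, and $F$ is tame and polynomial in $\xi$. Apply (3.3) with $S=L$; this commutes with changes of product chart.

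By Lemma 3.1, applied successively for $j\in L$, the terms with $N=\emptyset$ give the first term on the right. For $N\ne\emptyset$ put $L'=L\setminus N$. Removing the factor $e_{L'}\prod_{j\in L'}\chi_j$ from $e_LF_N\cdot Pu$ leaves a form on $M_{L'}$, and the sum of these defines $V_{L'L}(\xi)u$. By (3.4), applied also with one further index, its coefficients are tame and decay exponentially in $x_j$, $j\in N$, when $|\operatorname{Im}\xi|$ is small. ∎

*Proof of Theorem 3.* For real $\xi$ and $\eta>0$ define $u_L\in W^2(M_L)$, $L\subset I$, by descending induction:
$$u_I=\varphi,\qquad u_{L'}=-\big(H_{L'}-\lambda_{L'}(\xi)-i\eta\big)^{-1}\sum_{L'\subsetneq L\subset I}V_{L'L}(\xi)u_L .\tag{7.1}$$
Put $E^\eta(\xi)=\sum_{L\subset I}J_L(e_L\otimes u_L)$. It lies in $e^{\epsilon\rho}W^2$ for every $\epsilon>0$. By Lemma 7.1,
$$\big(H-\lambda_\emptyset(\xi)-i\eta\big)E^\eta(\xi)=-i\eta\,J_I(e_I\otimes\varphi).\tag{7.2}$$

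The wave operator is also the Abel limit
$$\Omega_I^-=\lim_{\eta\downarrow0}\ \eta\int_{-\infty}^0e^{\eta t}e^{itH}J_Ie^{-itG_I}\,dt .$$
Apply this to $b\otimes\varphi$ and insert the characteristic function of $\{\rho<r\}$ after $J_I$. The integrals in $t$ and $\xi$ may then be exchanged, and the $t$-integral gives $-i\eta(H-\lambda_\emptyset-i\eta)^{-1}$. For fixed $\eta$ this resolvent is bounded on $e^{\epsilon\rho}L^2$ when $\epsilon$ is small, so we may let $r\to\infty$. By (7.2),
$$\Omega^-(b\otimes\varphi)=\lim_{\eta\downarrow0}\ (2\pi)^{-|I|/2}\int b(\xi)E^\eta(\xi)\,d\xi .\tag{7.3}$$

Now fix $\xi^0\in\mathcal R$. Choose $R$, and then $\kappa$, so that Proposition 5.2 holds for every $H_L$ at $\lambda_L(\xi^0)$, and (5.6) holds for $\varphi$. Define $u_{L,\kappa}$ by (7.1) with $\varphi$, $H_{L'}$ and $V_{L'L}$ replaced by their deformations. These are meromorphic in $(\xi,\eta)$ near $\{\xi^0\}\times[0,1]$. Their poles occur only where some $\lambda_L(\xi)+i\eta$ is a pole of the deformed resolvent of $H_L$.

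For real $\xi$ and $\eta$ near 1, (5.3) and (5.4) give $u_L=e^{\kappa A_L}u_{L,\kappa}$. By analyticity this persists for $0<\eta\le1$. So $E^\eta(\xi)$ continues meromorphically to $\eta=0$. Call the result $E(\varphi,\xi)$. Near $\xi^0$ it is a holomorphic function divided by a power of
$$\prod_{L\subsetneq I}\big(\lambda_L(\xi)-\lambda_L(\xi^0)\big).$$
By (7.2) it satisfies the eigenvalue equation, so it is smooth on $M$. By (7.3) the formula of the theorem holds if $b$ is supported near $\xi^0$ and away from the zeros of this product.

Since $\Omega^-$ is bounded, that formula shows that $\langle E(\varphi,\xi),u\rangle$ is square-integrable in real $\xi$ near $\xi^0$, for each $u\in C_c^\infty$. The factors of the product define distinct smooth real hypersurfaces, because $\xi^0_j>0$. A pole along any of them would violate square-integrability. Hence $E(\varphi,\xi)$ is holomorphic near $\xi^0$, and the formula holds for all $b$ supported there. The local continuations agree, and a partition of unity completes the proof. ∎

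## 8. The moduli spaces

*Proof of Theorem 1.* The boundary divisors of $\overline{\mathcal M}_{g,n}$ may intersect themselves, so we pass to a cover.

There are finitely many mapping class group orbits of pairs $(\alpha,\beta)$ of disjoint, non-isotopic essential simple closed curves. Free groups and surface groups are conjugacy separable. So the fundamental group of the surface has a characteristic finite quotient in which $\alpha$ is not conjugate to $\beta^{\pm1}$, for any such pair. Let $\mathrm{Mod}'$ be the normal subgroup of finite index acting trivially on the conjugacy classes of this quotient. No two such curves are equivalent under $\mathrm{Mod}'$.

Let $M\to\mathcal M_{g,n}$ be the corresponding Galois cover. Choose $N$ so that $\mathrm{Mod}'$ contains the $N$th power of every Dehn twist. The charts $(z_j^{1/N},\tau)$ then define an orbifold compactification $\overline M$. Its boundary components correspond to the $\mathrm{Mod}'$-orbits of curves, so they have simple normal crossings.

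Taking roots translates $x_j$ and preserves the cusp metric. By Proposition 2.1 the Ricci metric therefore lifts to a multi-cusp metric.

In the standard notation $K_{\overline{\mathcal M}_{g,n}}+\partial\overline{\mathcal M}_{g,n}=\kappa_1+\lambda_1$, which is ample because $\kappa_1$ is ample and the Hodge class $\lambda_1$ is nef [ACG, Chapters XIII–XIV]. Its pull-back is $K_{\overline M}+Z$, so Proposition 2.2 applies. By uniqueness of complete Kähler–Einstein metrics, those of $M$ and its strata are the lifts of that of $\mathcal M_{g,n}$ and of the product metrics on the $\mathcal M_\Gamma$.

Apply Theorem 2 to $M$. The wave operators commute with the covering group, so we may take invariants. The strata of $\overline M$ over the stratum of $\Gamma$, with their normal branches, have quotient $\mathcal M_\Gamma/\operatorname{Aut}\Gamma$, with the branches labelled by the edges. Finally, the point subspace of a Riemannian product is the tensor product of the point subspaces. This gives the stated decomposition, once the norm on each summand is scaled by the constant coming from the cover. The wave operators preserve total degree, so the statement for functions is included. ∎

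*Proof of Theorem 4.* The ten boundary divisors of $\overline{\mathcal M}_{0,5}$ are smooth. Write $a\sim b$ if two distinct divisors meet. This relation defines the Petersen graph, which has no cycle of length less than five. Choose a path $a\sim b\sim a'\sim b'$ of distinct vertices. Then $a\not\sim b'$.

Each $M_b$ is the thrice-punctured hyperbolic sphere, with cusps labelled by the $c\sim b$. Put $S^b_{ca}=(\Omega_c^{b,+})^*\Omega_a^{b,-}$. Up to a unimodular factor, this is multiplication by an entry of the classical scattering matrix on the critical line. That entry is the continuation of a gamma factor times a Dirichlet series with positive coefficients, so it vanishes only on a discrete set.

Take non-zero $f_1,f_2\in C_c^\infty(\mathbb R_+)$, with the support of $f_2$ to the right of that of $f_1$. Put $k_1=S^b_{a'a}f_1$ and $k_2=S^{a'}_{b'b}f_2$, and consider
$$m(t)=\big\langle\Omega^-_{ab}(f_1\otimes e^{2it\xi^2}f_2),\ \Omega^+_{a'b'}(k_1\otimes e^{2it\xi^2}k_2)\big\rangle .$$
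If the scattering operator commuted with $\max(\xi_1,\xi_2)$, then $m$ would be constant.

Apply $e^{-itH}$ to both vectors and let $t\to+\infty$. In the first, use (6.3) with $j=b$. The wave packet in $x_b$ is then incoming and far away, so by (6.1) and (6.2) we may replace $\Omega_b^-$ by $J_b$. On $M_b$ use completeness to express the other factor in outgoing waves. Up to a phase and an error tending to zero, the first vector becomes
$$\sum_{c\sim b}J_{cb}\big(e^{-it\xi^2}S^b_{ca}f_1\otimes e^{it\xi^2}f_2\big),$$
which is outgoing in $x_c$ and incoming in $x_b$. In the same way, using (6.3) with $j=a'$, the second becomes
$$\sum_{c\sim a'}J_{a'c}\big(e^{-it\xi^2}k_1\otimes e^{it\xi^2}(S^{a'}_{b'c})^*k_2\big),$$
which is outgoing in $x_{a'}$ and incoming in $x_c$.

Two terms are asymptotically orthogonal unless they have the same outgoing label and the same incoming label. This occurs once, at the corner $\{a',b\}$. Hence $|m(t)|\to\|k_1\|^2\|k_2\|^2>0$.

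For $t\to-\infty$, a common time evolution transfers the delay to the first factor, and the same argument applies with the factors exchanged. Now the first vector is incoming in $x_a$ and the second is outgoing in $x_{b'}$. Since $a\not\sim b'$ they have no corner in common, and $m(t)\to0$. Thus $m$ is not constant.

If the incoming Eisenstein series were combinations of the outgoing ones at the same unordered pair of momenta, Theorem 3 would make this part of the scattering operator commute with $\max(\xi_1,\xi_2)$. This proves the last assertion. ∎

## Appendix: Product charts

We prove Lemma 1.2 by the usual construction of compatible collars. Let $\widehat M\to\overline M$ be the torus bundle of unit vectors in the line bundles $\mathcal O(Z_j)$, and let $\widehat Z_I$ be the preimage of $Z_I$. The sections $\sigma_j$ become equivariant complex functions on $\widehat M$. The map $(\sigma_j)_{j\in I}$ is a submersion near $\widehat Z_I$.

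By a partition of unity and averaging over the torus, there are vector fields $X_j(w)$ near $\widehat Z_j$, real-linear and equivariant in $w\in\mathbb C$, such that
$$X_j(w)\sigma_j=w,\qquad X_j(w)\sigma_l=0\ \text{ near }\widehat Z_j\cap\widehat Z_l,\quad l\ne j .$$
The map $(p,w)\mapsto\exp(X_j(w))p$ identifies the product of $\widehat Z_j$ and a disc equivariantly with a neighbourhood of $\widehat Z_j$. The disc coordinate is $\sigma_j$, and every other $\sigma_l$ is constant on the discs where it is small.

Suppose these product structures commute for the indices less than $j$. For $l=1,\dots,j-1$ in turn, extend $X_j|_{\widehat Z_l}$ to be constant along the $l$th discs. Patch this extension to $X_j$ with a cutoff depending only on $|\sigma_l|$. The displayed conditions are affine in $X_j$ and are preserved. The invariance obtained at earlier steps is preserved too, on smaller neighbourhoods, because the earlier structures commute. The new $X_j$ is constant along all the earlier discs, so its product structure commutes with theirs.

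We thus obtain compatible equivariant identifications of neighbourhoods of the $\widehat Z_I$ with $\widehat Z_I\times\{|w|<2\epsilon\}^I$. Take a small ball in $Z_I$ on which $|\sigma_l|>\epsilon/2$ for $l\notin I$, and a section of the torus bundle over it. The product of this section with $\{|w|<\epsilon\}^I$ projects to a chart of $\overline M$. Finitely many such charts cover. They satisfy (i) once $U_j\subset\{|\sigma_j|<\epsilon/2\}$.

Let $\gamma$ be a cutoff equal to 1 on $[0,2\epsilon/3]$ and supported in $[0,\epsilon)$. For (ii), multiply the functions
$$\prod_{j\in I}\gamma(|\sigma_j|)\prod_{l\notin I}\big(1-\gamma(|\sigma_l|)\big)$$
by the pull-backs of partitions of unity on the $Z_I$.

Use this partition to patch the flat connections for which the chosen sections are parallel. This gives unitary connections $\nabla$ on the $\mathcal O(Z_j)$; put $\vartheta_j=\operatorname{Im}(\nabla\sigma_j/\sigma_j)$. Finally, patch the metrics $\sum_{j\in I}(dx_j^2+e^{-2x_j}\vartheta_j^2)+|d\tau|^2$ with the same partition. On $U_l$ the partition and all the transition functions are independent of $z_l$, which gives (iii). The whole construction restricts to each $Z_I$. ∎
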